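\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\n}{\mathfrak n}
\newcommand{\X}{\mathfrak X}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\begin{center}
{\Large\bf Singular reduced Dirac structures with no smooth extension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct a Hamiltonian circle action on a polynomial Poisson manifold whose singular reduced space cannot be embedded, even locally, in a Poisson manifold or a closed Dirac manifold of \emph{any} dimension. The obstruction is a singular foliation of $\R^5$, generated by linear and quadratic vector fields, which near the origin is induced by no Lie algebroid. This answers a question of Androulidakis and Zambon.
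\end{abstract}

{\bf keywords:} singular reduction, Dirac structures, Poisson embeddings, singular foliations, Lie algebroids

\tableofcontents

\section{Introduction}

Let a compact Lie group $G$ act on a Poisson manifold $M$, with equivariant momentum map $P$. If the action is free, the reduced space $M_0=P^{-1}(0)/G$ is again a Poisson manifold, and invariant Hamiltonian systems descend to it \cite{MW,MR}. A similar result holds for the Dirac structures of \cite{C}, which underlie implicit Hamiltonian systems \cite{BvdS}. Regular reduction thus stays within the class of objects from which it starts.

In the presence of isotropy, $M_0$ is in general a singular space. It still carries an algebra of smooth functions with a Poisson bracket \cite{ACG,SL}. Blankenstein and Ratiu \cite{BR} extended this to implicit systems by means of \emph{topological Dirac structures}, in which a bracket and a space of derivations take the place of a vector bundle; see \cite{JRS} for later developments. One would like to know whether this departure from smooth geometry is necessary. Invariant functions embed $M_0$ locally in a Euclidean space. If the reduced bracket could be extended to a Poisson bracket on some ambient manifold, then every singular reduced system would be the restriction of a smooth one to an invariant subset.

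For quotients of symplectic manifolds this is the embedding problem of Cushman, discussed by Lerman, Montgomery and Sjamaar \cite{LMS}. Egilsson \cite{E} showed that the minimal embedding can fail, and Davis \cite{Da} and McMillan \cite{McM} obtained further lower bounds for the ambient dimension. These results leave room for embeddings of higher dimension, and such embeddings do occur: McMillan realizes a four-dimensional quotient by $\mathbb Z_3$ in a Poisson structure on $\R^{78}$. We know of no earlier quotient by a compact group for which all dimensions have been excluded.

There is a parallel question about modules of derivations. The image of the anchor of a Lie algebroid is a singular foliation, that is, a locally finitely generated involutive module of vector fields \cite{AS}. Androulidakis and Zambon \cite{AZ} observed that the converse fails globally, because the number of generators may be unbounded, and asked whether it holds \emph{locally}. Laurent-Gengoux, Lavau and Strobl \cite{LLS} showed that there need not be a Lie algebroid whose rank is the minimal number of generators. The question for arbitrary rank is listed as open in \cite{LLR}.

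The aim of this paper is to show that both smooth models can fail to exist. Consider on $\R^3$ the vector field of Jouanolou \cite{J},
\begin{equation}\label{X}
X=y_2^2\,\p_{y_1}+y_3^2\,\p_{y_2}+y_1^2\,\p_{y_3},
\end{equation}
and let $\F$ consist of all vector fields on $\R^5$ which along $\R^3$ are smooth multiples of $X$. We prove that no Lie algebroid, of any rank, induces $\F$ near the origin (Theorem \ref{thm:A}). We then produce $\F$ by singular reduction. This gives a Hamiltonian circle action on a Poisson structure on $\R^{24}$ whose reduced space has no local Poisson embedding (Theorem \ref{thm:B}). Both obstructions are formal, so they apply equally in the smooth, analytic and algebraic categories. The Poisson structure on $\R^{24}$ is symplectic on a dense open set, but not everywhere. Our result therefore settles the embedding problem in the Poisson and Dirac setting of \cite{BR}, and \emph{not} in the special case where $M$ is symplectic.

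The mechanism is as follows. Away from $\R^3$ the foliation is transitive, so any Lie algebroid inducing it is locally trivial there. Because $\R^3$ has codimension two, this trivial model determines what happens along $\R^3$, and it forces $X$ to be the only direction in which a certain Lax equation can be solved. Such a vector field is annihilated by a closed meromorphic one-form, whereas $X$ is not. Formal Levi decompositions were used for Lie algebroids in \cite{W,Z}, and for the embedding problem in \cite{McM}. The new step is the passage from the Levi factor to the Lax equation, which does not depend on the rank.

Section \ref{sec:def} fixes the definitions and links the two questions. Section \ref{sec:lax} derives the Lax equation, and Section \ref{sec:fol} deduces the result on foliations. The circle action is constructed in Section \ref{sec:red}. Section \ref{sec:con} gives a consequence for implicit Hamiltonian systems with first class constraints. Section \ref{sec:iso} shows that the obstruction disappears for foliations of finite codimension in the module of all vector fields, and Section \ref{sec:concl} concludes.

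\section{Smooth extensions and Lie algebroids}\label{sec:def}

Let $M$, $G$, $P$ and $M_0$ be as above. A function on $M_0$ is \emph{smooth} if it is induced by an element of $C^\infty(M)^G$, and the bracket of invariant functions induces a Poisson bracket $\{\cdot,\cdot\}_0$ on $C^\infty(M_0)$. In the terminology of \cite{BR}, this bracket together with the zero space of constraint derivations is the singular reduced Dirac structure.

We write $X_f=\{f,\cdot\}$. Recall that a Dirac structure on a manifold $N$ is a maximal isotropic subbundle $\D\subset TN\oplus T^*N$, and that the graph of a bivector field is a \emph{closed} Dirac structure exactly when the bivector field is Poisson \cite{C}.

\begin{definition}\label{def:ext}
A \emph{smooth extension} of $M_0$ at a point $o$ consists of a finite dimensional manifold $N$ with a closed Dirac structure $\D$, and a continuous map $\iota$ from a neighborhood of $o$ to $N$, with the following properties.
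\begin{itemize}
\item[1.] The pullback $\iota^*$ maps smooth functions to smooth functions, and every smooth germ at $o$ is a pullback.
\item[2.] For every $x$ and every $f\in C^\infty(N)$, the tangent vector $g\mapsto\{\iota^*f,\iota^*g\}_0(x)$ and the covector $df(\iota(x))$ form an element of $\D$.
\end{itemize}
\end{definition}

By the second condition, $\D$ projects onto the cotangent space at $\iota(o)$. Near that point it is therefore the graph of a Poisson structure, and $\iota^*$ preserves brackets. In particular, local Poisson embeddings are smooth extensions, and it suffices to consider Poisson manifolds $N$.

\begin{remark}
Without closedness an extension always exists. By the slice theorem and Schwarz's theorem \cite{S}, the smooth functions near $o$ are the smooth functions of finitely many invariants. Expressing the brackets of these invariants in this way defines a bivector field on a Euclidean space. It satisfies the Jacobi identity along $M_0$, but not necessarily elsewhere. \hfill$\blacklozenge$
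\end{remark}

We shall work with Taylor series. By a \emph{Lie algebroid over} a commutative algebra $B$ we mean a free $B$-module $E$ of finite rank with a Lie bracket and a $B$-linear Lie algebra homomorphism $\rho:E\to\Der B$, such that
\[
[a,fb]=f[a,b]+(\rho(a)f)\,b\qquad(a,b\in E,\ f\in B).
\]
We say that $E$ \emph{induces} the module $\rho(E)$. For $B=C^\infty(\R^n)$ this is the usual notion. If a singular foliation is induced by a Lie algebroid near the origin, then passing to complexified Taylor series gives a Lie algebroid over $\C[[x_1,\dots,x_n]]$. It induces the module generated by the Taylor series of the generators.

The link with Definition \ref{def:ext} is the conormal bundle of a coisotropic submanifold. Let $B=\C[[x_1,\dots,x_N]]$ carry a Poisson bracket, and let $\Phi$ be a surjective homomorphism from $B$ onto another formal power series ring $\OO$. Its kernel $\mathfrak k$ is generated by part of a coordinate system, so $\mathfrak k/\mathfrak k^2$ is a free $\OO$-module of finite rank. If $\{\mathfrak k,\mathfrak k\}\subset\mathfrak k$, then $\{\mathfrak k,\mathfrak k^2\}\subset\mathfrak k^2$, and the Leibniz rule gives the following well-known fact.

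\begin{proposition}\label{prop:conormal}
If $\{\mathfrak k,\mathfrak k\}\subset\mathfrak k$, then the Poisson bracket makes $\mathfrak k/\mathfrak k^2$ a Lie algebroid over $\OO$, with anchor $\rho(f)(\Phi g)=\Phi\{f,g\}$.
\end{proposition}

We also need the formal version of the local triviality of transitive Lie algebroids; compare \cite{Fe}. Let $E$ be a Lie algebroid over $A=\C[[y_1,\dots,y_n]]$ with surjective anchor, and choose $a\in E$ with $\rho(a)=\p_{y_1}$. Solving the linear differential equation $[a,b]=0$ in power series shows that $E$ has a basis of elements commuting with $a$. The centralizer of $a$ is thus free over $A'=\C[[y_2,\dots,y_n]]$, and the anchors of its elements have coefficients in $A'$. Those elements whose anchor has no $\p_{y_1}$-component form a Lie algebroid $E'$ over $A'$ with surjective anchor, and $E=Aa\oplus(A\otimes_{A'}E')$. By induction on $n$ we obtain:

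\begin{proposition}\label{prop:split}
A Lie algebroid over $A$ with surjective anchor is isomorphic to the semidirect product $\Der A\ltimes(A\otimes\h)$, for some finite dimensional complex Lie algebra $\h$.
\end{proposition}

\section{Symmetries and Lax equations}\label{sec:lax}

Put
\[
A=\C[[y_1,\dots,y_n]],\qquad \OO=A[[u_1,u_2]],
\]
and let $\m$ be the maximal ideal of $\OO$. Let $\G\subset\Der A$ be an involutive submodule whose elements vanish at the origin, and define
\begin{equation}\label{FG}
\F(\G)=(u_1,u_2)\Der\OO+\OO\,\G .
\end{equation}
This involutive module consists of the formal vector fields which are tangent to $\{u=0\}$ and restrict there to elements of $\G$. In this section we assume that $\F(\G)$ is induced by a Lie algebroid $E$ over $\OO$, and we work out what this implies for $\G$.

\paragraph{Lifting the symmetry.}
The module $\F(\G)$ contains the Lie algebra $\s\cong\mathfrak{sl}_2(\C)$ of traceless linear vector fields in $u_1,u_2$. All elements of $\F(\G)$ vanish at the origin. Hence each $\m^kE$ is a Lie ideal of finite codimension in $E$, and $\rho(\m^kE)\subset\m^{k+1}\Der\OO$. The closed subalgebra $\rho^{-1}(\s)$ is the inverse limit of its images $\mathfrak p_k$ in $E/\m^kE$, and these form a tower of surjections
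\[
\cdots\to\mathfrak p_2\to\mathfrak p_1\to\s
\]
of finite dimensional Lie algebras. By Levi's theorem, a homomorphism defined on $\s$ lifts through any such surjection. In the limit we get a copy of $\s$ in $E$ which $\rho$ maps identically to $\s$.

Now $\s$ acts on $E$ by the bracket. Let $U=E/\m E$. Complete reducibility, applied successively to the quotients $E/\m^kE$, gives an equivariant section $U\to E$. Hence there is an $\s$-equivariant isomorphism of $\OO$-modules
\[
E\cong\OO\otimes U=\prod_{d\geq0}A\otimes\C[u]_d\otimes U,
\]
where $\C[u]_d$ denotes the homogeneous polynomials of degree $d$.

Call a vector \emph{finite} if it lies in a finite dimensional $\s$-submodule. The module $\C[u]_d$ is irreducible of highest weight $d$, so a given irreducible module occurs in $\C[u]_d\otimes U$ for only finitely many $d$. It follows that the finite vectors of $\OO$ form the ring $A[u]$, and that those of $E$ form the module
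\[
E^{\rm fin}=A[u]\otimes U .
\]
The bracket and the anchor are equivariant, so they preserve finiteness. Thus $E^{\rm fin}$ is a Lie algebroid over $A[u]$. The gain is that its structure functions are \emph{polynomial} in $u$, and can be evaluated away from $u=0$.

Both $E$ and $\Der\OO$ are the products of their isotypic components, and the continuous equivariant map $\rho$ respects these decompositions. Therefore every finite element of $\F(\G)$ has a finite preimage under $\rho$, and every invariant element has an invariant preimage.

\paragraph{Restriction to a transversal.}
Let $J\subset A[u]$ be the ideal $(u_1-1,u_2)$. The elements $a\in E^{\rm fin}$ with $\rho(a)J\subset J$ form a subalgebra in which $JE^{\rm fin}$ is an ideal. Denote the quotient by $E_1$. It is the kernel of the $A$-linear map
\[
A\otimes U=E^{\rm fin}/JE^{\rm fin}\longrightarrow A^2,\qquad
a\mapsto(\rho(a)u_1,\rho(a)u_2)\big|_{u=(1,0)} .
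\]
This map is onto, because the vector fields in $\s$ span the tangent plane at $(1,0)$. So $E_1$ is free, and is a Lie algebroid over $A$. Its anchor $\rho_1$ is surjective, since finite preimages of the vector fields $u_1\p_{y_j}$ define elements of $E_1$ with anchors $\p_{y_j}$.

The element $e=u_2\p_{u_1}$ of $\s$ spans the stabilizer of $(1,0)$. It defines an element $L\in E_1$ with $\rho_1(L)=0$. Since $e$ maps $A[u]$ into $J$, the operator $[L,\cdot\,]$ on $E_1\subset A\otimes U$ is given by the action of $e$ on the factor $U$. We claim that
\begin{equation}\label{cent}
\G=\{\rho_1(b)\mid b\in E_1,\ [L,b]=0\}.
\end{equation}

Indeed, an element $Y\in\G$ is an invariant element of $\F(\G)$, so it has an invariant preimage in $E^{\rm fin}$. The class of this preimage lies in $E_1$, commutes with $L$, and has anchor $Y$.

Conversely, let $b\in E_1$ commute with $L$. Then $b\in A\otimes U^e$, where $U^e$ is the kernel of $e$ on $U$. Evaluation at $(1,0)$ is an isomorphism
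\begin{equation}\label{hartogs}
(\C[u]\otimes U)^{\s}\longrightarrow U^e .
\end{equation}
To see this, note that a vector fixed by the stabilizer of $(1,0)$ extends uniquely to an $SL_2$-equivariant regular map $\C^2\setminus\{0\}\to U$, and that every regular function on $\C^2\setminus\{0\}$ is a polynomial. Hence $b$ is the value at $u=(1,0)$ of an invariant element $a\in E^{\rm fin}$. The functions $\rho(a)y_j\in A[u]$ are $\s$-invariant, and so they do not depend on $u$. Consequently
\[
\rho_1(b)=\sum_j(\rho(a)y_j)\big|_{u=(1,0)}\,\p_{y_j}
=\sum_j(\rho(a)y_j)\big|_{u=0}\,\p_{y_j}.
\]
The right-hand side belongs to $\G$, because $\rho(a)\in\F(\G)$. This proves (\ref{cent}).

Finally, write $E_1=\Der A\ltimes(A\otimes\h)$ as in Proposition \ref{prop:split}. Then $L\in A\otimes\h$, and $Y+\psi$ commutes with $L$ if and only if $YL=[L,\psi]$. We have arrived at the following result.

\begin{proposition}\label{prop:lax}
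Suppose that $\F(\G)$ is induced by a Lie algebroid over $\OO$. Then there are a finite dimensional complex Lie algebra $\h$ and an element $L\in A\otimes\h$ such that
\begin{equation}\label{lax}
\G=\{Y\in\Der A\mid YL=[L,\psi]\ \text{for some}\ \psi\in A\otimes\h\}.
\end{equation}
\end{proposition}

\begin{remark}
Any vector field satisfies a Lax equation, for instance with $L$ constant. The force of (\ref{lax}) is that \emph{only} the elements of $\G$ do. This comes from (\ref{hartogs}), which is where the codimension two is used. \hfill$\blacklozenge$
\end{remark}

\section{A singular foliation without a Lie algebroid}\label{sec:fol}

We first show that (\ref{lax}) is an integrability condition. Let $K$ be the field of fractions of $A$. By a \emph{meromorphic one-form} we mean an expression $\sum f_j\,dy_j$ with $f_j\in K$. Two classical facts will be used.
\begin{itemize}
\item[1.] If $\mathfrak l\subset\mathfrak{gl}(V)$ is a Lie algebra and $H$ is the smallest algebraic subgroup of $GL(V)$ whose Lie algebra $\bar{\mathfrak l}$ contains $\mathfrak l$, then $H$ is connected and $[\bar{\mathfrak l},\bar{\mathfrak l}]\subset\mathfrak l$ (Chevalley; see \cite[\S7]{Bo}).
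\item[2.] If an algebraic group acts on an irreducible variety, then some dense invariant open subset admits a morphism onto an affine variety whose fibers are the orbits (Rosenlicht \cite{Ro}).
\end{itemize}

Suppose that $\G$ is given by (\ref{lax}), and that its rank $\dim_K(K\otimes\G)$ is less than $n$. Clearing denominators, we find
\begin{equation}\label{laxK}
K\otimes_A\G=\{Y\in K\otimes_A\Der A\mid YL\in[K\otimes\h,L]\}.
\end{equation}
Apply the first fact to $\mathfrak l=\ad\h\subset\mathfrak{gl}(\h)$, and regard $L$ as a $K$-valued point of the affine space $\h$. Let $Z\subset\h$ be the smallest $H$-invariant closed subset defined over $\C$ which contains $L$. It is irreducible, since $H$ is connected. Let $q:Z^\circ\to T$ be a quotient as in the second fact. By the minimality of $Z$, the point $L$ lies in $Z^\circ$.

For a regular function $f$ on $T$, consider $f(q(L))\in K$. If $Y\in\G$, then $YL$ is tangent to the orbit of $L$, and so $Y$ annihilates $f(q(L))$. If one of these elements of $K$ is not constant, its differential is a nonzero closed meromorphic one-form which annihilates $\G$.

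Otherwise $q(L)$ is a complex point of $T$. Then $L$ is a $K$-valued point of a single orbit $O$, defined over $\C$. For $z\in O$ let $\bar{\mathfrak l}_z\subset\bar{\mathfrak l}$ be the isotropy algebra. The connected group $H$ acts trivially on $\bar{\mathfrak l}/\mathfrak l$, so the subspace
\[
\mathfrak q=\mathfrak l+\bar{\mathfrak l}_z
\]
does not depend on $z$. Each linear form $\lambda$ on $\bar{\mathfrak l}$ which vanishes on $\mathfrak q$ therefore defines a regular one-form $\omega_\lambda$ on $O$, by
\[
\omega_\lambda(a\cdot z)=\lambda(a)\qquad(a\in\bar{\mathfrak l},\ z\in O).
\]
This form is closed, because it is constant on each fundamental vector field and $\lambda$ vanishes on $[\bar{\mathfrak l},\bar{\mathfrak l}]$. The common kernel of the forms $\omega_\lambda$ at $z$ is $\mathfrak q\cdot z=[\h,z]$. By (\ref{laxK}), the pullbacks $L^*\omega_\lambda$ are closed meromorphic one-forms whose common kernel is $K\otimes\G$. As the rank of $\G$ is less than $n$, one of them is nonzero.

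Combining the two cases with Proposition \ref{prop:lax} gives:

\begin{proposition}\label{prop:form}
If $\G$ has rank less than $n$ and $\F(\G)$ is induced by a Lie algebroid over $\OO$, then $\G$ is annihilated by a nonzero closed meromorphic one-form.
\end{proposition}

From now on $n=3$, and $X$ is the vector field (\ref{X}). We use Jouanolou's theorem \cite{J}, for which see also \cite{MNS}:
\begin{equation}\label{jou}
\text{if } g\in\C[y_1,y_2,y_3] \text{ is nonzero and divides } Xg, \text{ then } g \text{ is constant.}
\end{equation}

Suppose that $\alpha/g$ is a nonzero closed meromorphic one-form which annihilates $X$, where $g\in A$ and $\alpha$ has coefficients in $A$. Then $g\,d\alpha=dg\wedge\alpha$ and $\alpha(X)=0$. Since $X$ is homogeneous, the same two equations hold for the lowest order homogeneous parts of $\alpha$ and $g$. So there is a nonzero closed \emph{rational} one-form $\omega$ with $\omega(X)=0$. By Cartan's formula, its Lie derivative $\mathcal L_X\omega$ vanishes.

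Write $\omega=\alpha_0/g_0$, where no irreducible factor of the polynomial $g_0$ divides all coefficients of $\alpha_0$. Then
\[
g_0\,\mathcal L_X\alpha_0=(Xg_0)\,\alpha_0 ,
\]
so $g_0$ divides $Xg_0$ and is constant by (\ref{jou}). Hence $\omega=df$ for a nonconstant polynomial $f$ with $Xf=0$. This contradicts (\ref{jou}).

By Proposition \ref{prop:form}, the module $\F(AX)$ is thus not induced by any Lie algebroid over $\OO$. We have proved our first main result.

\begin{theorem}\label{thm:A}
Let $\F$ be the singular foliation of $\R^5$ generated by the eleven vector fields
\begin{equation}\label{gens}
u_i\p_{u_k},\qquad u_i\p_{y_j},\qquad y_2^2\,\p_{y_1}+y_3^2\,\p_{y_2}+y_1^2\,\p_{y_3}
\qquad(i,k=1,2;\ j=1,2,3).
\end{equation}
There is no neighborhood of the origin on which $\F$ is induced by a Lie algebroid of finite rank. More strongly, the module $\F(AX)$ which these vector fields generate over $\OO=\C[[u_1,u_2,y_1,y_2,y_3]]$ is not induced by any Lie algebroid over $\OO$.
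\end{theorem}

\begin{remark}\label{rem:sharp}
Both the nonlinearity and the codimension matter. If $X$ is replaced by a linear vector field, then the generators (\ref{gens}) span a finite dimensional Lie algebra. If there is only one variable $u$, then $u\p_u$, $u\p_{y_j}$ and $X$ are the anchors of a frame of a Lie algebroid of rank five, whose brackets are those of $h,\zeta_j,\xi$ in (\ref{br}) below. The next section starts from this algebroid and raises the codimension by taking a quotient. \hfill$\blacklozenge$
\end{remark}

\section{Singular reduction}\label{sec:red}

\paragraph{The Poisson manifold.}
Let $(\epsilon,y_1,y_2,y_3,\tau)$ be coordinates on $\C^5$, and let $p_\epsilon,p_1,p_2,p_3,p_\tau$ be the conjugate momenta, with $\{p_\epsilon,\epsilon\}=1$ and so on. Write $X=\sum X^k\p_{y_k}$, and consider on $T^*\C^5$ the holomorphic functions
\[
h=\epsilon p_\epsilon,\qquad \zeta_j=\epsilon p_j,\qquad \xi=\sum_kX^kp_k+\tau p_\tau .
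\]
Up to skew symmetry, the nonzero brackets of the ten functions $\epsilon,y_j,\tau,h,\zeta_j,\xi$ are
\begin{equation}\label{br}
\begin{gathered}
\{h,\epsilon\}=\epsilon,\qquad \{h,\zeta_j\}=\zeta_j,\qquad \{\zeta_j,y_j\}=\epsilon,\\
\{\xi,y_k\}=X^k,\qquad \{\xi,\tau\}=\tau,\qquad \{\xi,\zeta_j\}=-\sum_k\frac{\p X^k}{\p y_j}\,\zeta_k .
\end{gathered}
\end{equation}
Where $\epsilon\tau\neq0$, these ten functions are coordinates on $T^*\C^5$. Hence (\ref{br}) defines a holomorphic Poisson structure on $\C^{10}$, nondegenerate where $\epsilon\tau\neq0$. We turn it into a real Poisson structure in the usual way: the conjugate coordinates have the conjugate brackets, and holomorphic functions commute with antiholomorphic ones.

Let $M=\C^{10}\times\C^2\cong\R^{24}$ be the product with the symplectic space $\C^2$, whose coordinates satisfy
\[
\{s_k,\bar s_l\}=\mathrm i\,\delta_{kl},\qquad \{s_k,s_l\}=0 .
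\]
The real function
\begin{equation}\label{P}
P=\mathrm i(h-\bar h)+|s_1|^2+|s_2|^2
\end{equation}
is the momentum map of a linear circle action. The coordinates $\epsilon$ and $\zeta_j$ have weight $1$, the $s_k$ have weight $-1$, and $y_j,\tau,h,\xi$ are invariant. Let $M_0=P^{-1}(0)/S^1$, and let $o\in M_0$ be the image of the origin. The level set $P^{-1}(0)$ is a smooth hypersurface, so the singularities of $M_0$ are caused by isotropy. On the dense open part of the level set where $\epsilon\tau\neq0$, the action is free and the quotient is symplectic.

\paragraph{A formal coisotropic subspace.}
Let $\hat B$ be the ring of complex formal power series in the twelve coordinates and their conjugates, with the bracket just defined. Let $\mathfrak c\subset\hat B$ be the ideal generated by
\[
\tau,\ h,\ \zeta_1,\ \zeta_2,\ \zeta_3,\ \xi\quad\text{and all twelve conjugate coordinates.}
\]
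It is invariant under the circle and contains $P$. It is also closed under the bracket. Indeed, by (\ref{br}), the brackets among $\tau,h,\zeta_j,\xi$ lie in $(\tau,\zeta_1,\zeta_2,\zeta_3)$. The bracket of two conjugate coordinates is a polynomial in the conjugate coordinates without constant term. The remaining brackets of generators vanish.

We have $\hat B/\mathfrak c=\C[[\epsilon,s_1,s_2,y_1,y_2,y_3]]$. Its invariant subring is the formal power series ring
\[
\OO=\C[[u_1,u_2,y_1,y_2,y_3]],\qquad u_i=\epsilon s_i .
\]
Each $f\in\mathfrak c$ acts on $\hat B/\mathfrak c$ by the derivation $\{f,\cdot\}$. This derivation depends $\hat B$-linearly on $f$, and on the generators it is given by
\[
h\mapsto\epsilon\p_\epsilon,\qquad \zeta_j\mapsto\epsilon\p_{y_j},\qquad \xi\mapsto X,\qquad \bar s_k\mapsto-\mathrm i\,\p_{s_k}.
\]
All other generators act by zero.

An \emph{invariant} element of $\mathfrak c$ is a combination of the generators with coefficients of the opposite weights. Here $h$ and $\xi$ have weight $0$, while $\zeta_j$ and $\bar s_k$ have weight $1$. The elements of weight $-1$ in $\hat B/\mathfrak c$ form the module $\OO s_1+\OO s_2$. The derivations of $\OO$ defined by invariant elements of $\mathfrak c$ therefore form the $\OO$-module generated by
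\begin{equation}\label{induced}
h\mapsto u_1\p_{u_1}+u_2\p_{u_2},\qquad \mathrm i\,s_i\bar s_k\mapsto u_i\p_{u_k},\qquad s_i\zeta_j\mapsto u_i\p_{y_j},\qquad \xi\mapsto X .
\end{equation}
This is precisely the module $\F(AX)$ of Theorem \ref{thm:A}.

\paragraph{Nonexistence of an extension.}
Given a complex valued smooth germ on $M_0$ at $o$, represent it by an invariant function on $M$, take the Taylor series at the origin, and reduce modulo $\mathfrak c$. Two representatives differ by a smooth multiple of $P$, because $dP\neq0$. As $P\in\mathfrak c$, we obtain a well-defined homomorphism $\Psi$ from the germs to $\OO$. It is onto, by Borel's lemma and averaging over the circle.

Suppose that $(N,\iota)$ is a smooth extension of $M_0$ at $o$. As noted in Section \ref{sec:def}, we may assume that $N$ is a Poisson manifold and that $\iota^*$ preserves brackets. The composite $\Psi\circ\iota^*$ is a surjective local homomorphism into $\OO$, so it vanishes on flat germs. It thus induces a surjection
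\[
\Phi:B\to\OO,
\]
where $B$ is the Poisson algebra of complex Taylor series of $N$ at $\iota(o)$. Let $\mathfrak k=\ker\Phi$.

The Taylor series of a function $f$ on $N$ lies in $\mathfrak k$ if and only if $\iota^*f$ is represented by an invariant function with Taylor series in $\mathfrak c$. Since $\mathfrak c$ is closed under the bracket, so is $\mathfrak k$. By Proposition \ref{prop:conormal}, $\mathfrak k/\mathfrak k^2$ is a Lie algebroid over $\OO$. Its anchors are derivations defined by invariant elements of $\mathfrak c$, so they lie in $\F(AX)$. Conversely, each of the invariant polynomials in (\ref{induced}) is of the form $\iota^*f$ near $o$, so every generator of $\F(AX)$ is an anchor. Hence $\mathfrak k/\mathfrak k^2$ induces $\F(AX)$, contrary to Theorem \ref{thm:A}. This establishes the second main result.

\begin{theorem}\label{thm:B}
Let $M=\R^{24}$ carry the polynomial Poisson structure defined above, which is symplectic on a dense open set, and let $S^1$ act linearly with momentum map (\ref{P}). The singular reduced space $M_0=P^{-1}(0)/S^1$ has no smooth extension at $o$. In particular, no neighborhood of $o$ is a Poisson subspace of a finite dimensional Poisson manifold.
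\end{theorem}

\begin{remark}
The same argument shows that the completed algebra of $M_0$ at $o$ is not a quotient of any Poisson algebra of formal power series in finitely many variables. No finite order computation can detect this. The maximal ideal $\m_o$ of that algebra is a Poisson ideal, since invariants have no linear terms in $s,\bar s$. Hence $\m_o/\m_o^k$ is a finite dimensional Lie algebra for each $k$, and the $k$th truncation of $M_0$ embeds in its dual with the Lie--Poisson bracket. \hfill$\blacklozenge$
\end{remark}

\section{Singular constraints}\label{sec:con}

Theorem \ref{thm:A} also limits the scope of reduction by momentum maps. Let $V_1,\dots,V_{11}$ be the vector fields (\ref{gens}), and put $\phi_a=\langle p,V_a\rangle\in C^\infty(T^*\R^5)$. Since $\F$ is involutive, the ideal $\mathcal I$ generated by the $\phi_a$ is closed under the Poisson bracket. In other words, the $\phi_a$ are first class constraints. They are the algebraic equations of an implicit Hamiltonian system in the sense of \cite{BR}. Its phase space is $T^*\R^5\times\R^{11}$, its closed Dirac structure is given by the canonical bracket and the distribution spanned by the $\p_{\lambda_a}$, and its Hamiltonian is $\sum\lambda_a\phi_a$.

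One may try to close the gauge algebra by choosing other generators of $\mathcal I$, as many as one likes. Suppose that $\psi_1,\dots,\psi_r$ generate $\mathcal I$ near the origin. Suppose also that there is a Lie algebroid near the origin of $T^*\R^5$ with a frame $e_1,\dots,e_r$ such that
\begin{equation}\label{gauge}
\rho(e_i)-X_{\psi_i}\in\mathcal I\cdot\X(T^*\R^5)\qquad(i=1,\dots,r).
\end{equation}
All functions in $\mathcal I$ vanish on the zero section. Along the zero section, the Hamiltonian vector field of $\sum f_a\phi_a$ equals $\sum f_aV_a$. So the anchors $\rho(e_i)$ are tangent to the zero section, and their restrictions generate $\F$. The Lie algebroid then restricts to one which induces $\F$, and this is impossible.

\begin{proposition}
Near the origin, no finite system of generators of the first class ideal $\mathcal I$ satisfies (\ref{gauge}) for any Lie algebroid. In particular, $\mathcal I$ is not generated by the components of a momentum map of a finite dimensional Lie algebra.
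\end{proposition}

\section{Isolated singularities}\label{sec:iso}

The foliation of Theorem \ref{thm:A} fails to be transitive along a submanifold of positive dimension. We now show that there is no obstruction when transitivity fails only at one point, and only to finite order. Let $\m\subset C^\infty(\R^n)$ be the ideal of the origin, let $\X=\X(\R^n)$, and let $\F$ be an involutive module with
\begin{equation}\label{finite}
\m^k\X\subset\F\subset\m\X\qquad\text{for some }k\geq1 .
\end{equation}

Let $T$ be the free associative algebra over $C^\infty(\R^n)$ on noncommuting variables $v_1,\dots,v_n$. Consider the two-sided ideals
\[
\n=(v_1,\dots,v_n),\qquad \n'=(v_1-x_1,\dots,v_n-x_n),
\]
and put $W=T/\n^k\n'$. Let $\mathrm{ev}:W\to T/\n'=C^\infty(\R^n)$ be the projection. The words of length $k$ form a basis of $\n^k$ as a right $T$-module, and hence a basis of $\n^k/\n^k\n'$ over $C^\infty(\R^n)$. Therefore $W$ is free over $C^\infty(\R^n)$ on the words of length at most $k$. This freeness is the reason for using noncommuting variables.

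Let $E$ be the set of $\R$-linear derivations of $W$ which preserve $C^\infty(\R^n)$, $\n W$ and $\n'W$. It is a Lie algebra and a module over $C^\infty(\R^n)$. Restriction to $C^\infty(\R^n)$ defines an anchor $\rho$. An element $\delta\in E$ is determined by the elements $a_i=\delta v_i\in\n W$, because preserving $\n'W$ forces $\delta x_i=\mathrm{ev}(a_i)$. Conversely, let $a_1,\dots,a_n\in\n W$ be arbitrary and lift them to $\n$. The same formulas define a derivation of $T$ which preserves $\n$ and $\n'$, and so descends to $W$. Thus $E\cong(\n W)^n$ is free of finite rank, and is a Lie algebroid.

Dividing $W$ by $\n^k$ and by all commutators gives $C^\infty(\R^n)\otimes\R[v]/(v)^k$. On this algebra $\delta$ acts as $\rho(\delta)+j(\delta)$, where
\[
j:E\to C^\infty(\R^n)\otimes(\m\X/\m^k\X)
\]
is a surjective module map satisfying
\[
j[\delta,\delta']=\rho(\delta)j(\delta')-\rho(\delta')j(\delta)+[j(\delta),j(\delta')].
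\]
Since $\F/\m^k\X$ is a Lie subalgebra of $\m\X/\m^k\X$, the preimage under $j$ of $C^\infty(\R^n)\otimes(\F/\m^k\X)$ is a Lie subalgebroid of $E$. It is spanned by those $\delta$ for which the $a_i$ have constant coefficients and $\sum a_i(x)\p_{x_i}\in\F$. Their anchors are the polynomial vector fields of degree at most $k$ in $\F$. By (\ref{finite}) these generate $\F$, which proves:

\begin{proposition}
Every singular foliation of $\R^n$ satisfying (\ref{finite}) is induced by a Lie algebroid of finite rank.
\end{proposition}

\section{Conclusions}\label{sec:concl}

We have shown that singular reduction leads out of smooth Dirac geometry in an essential way. Already for a linear circle action on a polynomial Poisson manifold, the reduced structure need not be the restriction of a smooth closed one, however many dimensions are added. Topological Dirac structures therefore cannot be replaced by closed Dirac structures on ambient manifolds. The underlying reason is that a singular foliation, even a polynomial one, need not come locally from a Lie algebroid.

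The embedding problem remains open when $M$ is symplectic. Our method does not reach that case directly: it needs a nonintegrable foliation on the fixed point set of the action, and on the fixed point set in a symplectic manifold the Hamiltonian vector fields are locally transitive.

\end{document}
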